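\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\title[Morse subsets of amenable groups]{Hyperbolic spaces of bounded growth are Morse subsets of amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\from}{\colon\thinspace}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1:}\ }
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dep}{dep}

\begin{document}
\begin{abstract}
We prove that every hyperbolic geodesic space of bounded growth, in particular every hyperbolic group and every real hyperbolic space, is quasi-isometric to a Morse subset of a finitely generated elementary amenable group.
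The contraction gauge of the subset can be made to grow arbitrarily slowly.
The proof uses iterated Dehn filling of virtually special groups.
\end{abstract}
\maketitle

The purpose of this paper is to prove the following result.

\begin{theorem}
Let $\Y$ be a hyperbolic geodesic space of bounded growth, and let $\kappa\from[0,\infty)\to[0,\infty)$ be non-decreasing and unbounded.
There is a finitely generated (locally finite)-by-(virtually abelian) group $G$ and a quasi-isometric embedding of $\Y$ into a Cayley graph of $G$ whose image has contraction gauge at most $\kappa+C$, for some constant $C$.
\end{theorem}

Here $\Y$ has \emph{bounded growth} if, for some $R>r>0$, every ball of radius $R$ can be covered by a bounded number of balls of radius $r$.
If $\Z$ is a set of vertices in a graph and $\pi_\Z(x)$ is the set of points of $\Z$ closest to $x$, then the \emph{contraction gauge} of $\Z$ is
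\[\sigma(r):=\sup\{\diam(\pi_\Z(x)\cup\pi_\Z(y))\mid d(x,y)\leq d(x,\Z)\leq r\}.\]
The set $\Z$ is \emph{strongly contracting} if $\sigma$ is bounded.
It is \emph{Morse} if quasi-geodesics with endpoints on $\Z$ stay in a neighborhood of $\Z$ whose size depends only on their constants.
This is equivalent to $\sigma(r)/r\to 0$ \cite{ACGH}.
A quasi-isometric embedding is \emph{stable} if any two quasi-geodesics with the same endpoints in its image are at Hausdorff distance bounded in terms of their constants \cite{DT}.

\begin{corollary}
The following are equivalent for a geodesic metric space $\Y$:
\begin{enumerate}
\item $\Y$ is hyperbolic and has bounded growth.
\item $\Y$ embeds stably in a finitely generated group.
\item $\Y$ embeds stably in a finitely generated elementary amenable group.
\end{enumerate}
In particular, amenable groups can have arbitrarily large stable dimension, and every finite dimensional compact metrizable space embeds in the Morse boundary of an amenable group.
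\end{corollary}

Cashen \cite{Cashen} proved that in a CAT(0) space a sublinear contraction gauge is automatically bounded.
In a Cayley graph a bounded gauge has algebraic consequences: Eike and Zalloum \cite{EZ} showed that a strongly contracting geodesic ray forces the group to be virtually cyclic or acylindrically hyperbolic.
The theorem says that once the gauge is allowed to be unbounded, however slowly it grows, even a contracting copy of $\HH^n$ does not force the group to be non-amenable.

Cordes and Hume \cite{CH} introduced stable dimension, the supremum of the asymptotic dimensions of stable subsets.
They showed that stable subsets of right-angled Artin groups are quasi-trees, whereas each $\HH^n$ embeds stably in some mapping class group, by work of Leininger and Schleimer \cite{LS}.
They also remarked that no amenable group was known to contain even a Morse ray, apart from the virtually cyclic ones.
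No solvable group gives an example, by a theorem of Dru\c{t}u and Sapir \cite{DS}.

Our group $G$ depends on $\Y$.
It is a direct limit of hyperbolic groups, so it is not finitely presented unless it is virtually cyclic.
We do not know whether one amenable group can contain every $\HH^n$ stably, or whether a finitely presented one can contain $\HH^2$ stably.
Standard facts about hyperbolic spaces and groups, which we use freely, can be found in \cite{BH}.

\begin{proof}[Proof of the corollary]
Clearly (3) implies (2).
A stably embedded space is hyperbolic \cite{DT}, and a space that embeds quasi-isometrically in a Cayley graph has bounded growth, so (2) implies (1).
Assume (1) and apply the theorem with $\kappa(r)=\sqrt{r}$.
The image of $\Y$ is Morse, so a quasi-geodesic with endpoints on the image is close to the image of a quasi-geodesic of $\Y$.
Since $\Y$ is hyperbolic, the embedding is stable.
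For the last statement take $\Y=\HH^n$, and recall that a stable embedding induces a topological embedding of Morse boundaries \cite{Cordes}.
\end{proof}

The theorem follows from two propositions, for which we need some terminology.
Let $Q$ be a finite product of infinite dihedral groups, each generated by two involutions.
Its Cayley graph is a standard integer grid, with the identity at the origin.
A \emph{box} is a product of finite intervals in the grid.
Left translation by $Q$ permutes the boxes.
Closest point projection $c_B$ to a box $B$ acts coordinatewise.
It either collapses a given edge or sends it to an edge with the same label.

Let $G$ have a finite symmetric generating set $S$, and let $\chi\from G\to Q$ be a homomorphism sending each element of $S$ to a generator of $Q$ or to the identity.
A word $u$ over $S$ traces a path in the grid from the origin, pausing at the letters killed by $\chi$.
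Let $u^B$ be the word obtained from $u$ by erasing the letters whose edges are collapsed by $c_B$.
Call $\chi$ a \emph{grid map} if
\[u=1\text{ in }G\quad\Longrightarrow\quad u^B=1\text{ in $G$ for every box $B$.}\]
In that case the element of $G$ represented by $u^B$ depends only on $B$ and the element represented by $u$.
Say that $f\from\Y\to G$ \emph{drifts} if every geodesic segment of $\Y$ can be cut into two subsegments on each of which $\chi\circ f$ is a quasi-isometric embedding, with constants independent of the segment.

Throughout, `virtually special' means virtually the fundamental group of a compact special cube complex \cite{HW08}.

\begin{proposition}\label{start}
For every $n\geq 2$ there is a virtually special hyperbolic group $G$ with a grid map and a drifting quasi-isometric embedding $\HH^n\to G$.
\end{proposition}

\begin{proposition}\label{limit}
Let $G$ be a virtually special hyperbolic group with a grid map $\chi$, and let $f\from\Y\to G$ be a drifting quasi-isometric embedding of a geodesic space.
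Let $\kappa$ be as in the theorem.
Then $\chi$ factors through a quotient $G_\infty$ of $G$ such that $G_\infty\to Q$ has locally finite kernel and $\Y\to G_\infty$ is a quasi-isometric embedding whose image has contraction gauge at most $\kappa+C$, for some $C$.
\end{proposition}

\begin{proof}[Proof of the theorem]
By a theorem of Bonk and Schramm \cite{BS}, a hyperbolic geodesic space of bounded growth embeds quasi-isometrically in some $\HH^n$.
Compose with the embedding of Proposition~\ref{start}.
The composition drifts, since geodesics of $\Y$ are sent uniformly close to geodesics of $\HH^n$.
Apply Proposition~\ref{limit}.
\end{proof}

The closest earlier construction is that of elementary amenable lacunary hyperbolic groups by Olshanskii, Osin, and Sapir \cite{OOS}.
They make the subgroups lying over longer and longer intervals of $\mathbb{Z}$ finite, using very long relations, and we do the same over boxes.
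Their groups are (locally finite)-by-cyclic, so they have asymptotic dimension one and cannot contain $\HH^2$.
Our approximating groups are not virtually free, and we make subgroups finite by the induction on height of Agol, Groves, and Manning \cite{AGM09,Agol}.
We organize that induction with a system of retractions, a device also used in \cite{ABJLMS}.
The embedding of $\HH^n$ cannot be an orbit map of a lattice.
Instead we attach involutions to a family of hyperplanes, and decide at each hyperplane, according to its position relative to a basepoint, which of them to apply.

We now state the results on Dehn filling that we need.
A \emph{peripheral structure} on a hyperbolic group $G$ is a finite family $\PP$ of infinite quasi-convex subgroups that is \emph{almost malnormal}: if $P,P'\in\PP$ and $P\cap gP'g^{-1}$ is infinite then $P=P'$ and $g\in P$.
A \emph{filling} is the quotient $\bar G$ of $G$ by the normal closure of finite index normal subgroups $N_P\lhd P$, for $P\in\PP$.
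A statement holds for \emph{sufficiently long} fillings if it holds whenever the $N_P$ avoid a certain finite subset of $G\setminus\{1\}$.
Bars denote images in $\bar G$.

Fix a finite generating set $S$ of $G$.
We write $d$ for the word metric defined by $S$ on $G$ or on any of its quotients.
Enlarge $S$ to a finite set $S'$ containing generators for each $P\in\PP$, and let $L$ bound the $S$--lengths of the elements of $S'$.
The \emph{cusped space} $X$ \cite{GM08} is obtained from the Cayley graph of $(G,S')$ by attaching a \emph{horoball} to each peripheral coset $gP$.
The horoball has vertices $(x,j)$ for $x\in gP$ and $j\geq 0$, with $(x,0)=x$.
It has an edge from $(x,j)$ to $(x,j+1)$, and an edge from $(x,j)$ to $(y,j)$ when $0<d_P(x,y)\leq 2^j$, where $d_P$ is the word metric on the coset.
For $z=(x,j)$ write $\dep z:=j$ for its \emph{depth}, and put $z^\circ:=x$.
Adjacent vertices $z,z'$ satisfy $d(z^\circ,z'^\circ)\leq L2^{\dep z}$, so
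\begin{equation}\label{exp}
d(x,z^\circ)\leq L2^{d_X(x,z)}\qquad\text{for $x\in G$ and all vertices $z$ of $X$.}
\end{equation}
A filling has a cusped space $\bar X$, built from the images of $S'$ and $\PP$, which satisfies \eqref{exp} with the same $L$.

The \emph{height} of $H<G$ is the largest number of distinct left cosets of $H$ whose stabilizers have infinite intersection.
It is zero exactly when $H$ is finite, and it is finite when $H$ is quasi-convex \cite{GMRS}.

\begin{description}
\item[Long fillings] Sufficiently long fillings are injective on any given finite set \cite{Osin}.
There is a $\delta$ such that $\bar X$ is $\delta$--hyperbolic for all sufficiently long fillings \cite[Theorem~2.19]{GM18}; see also \cite{AGM09}.
\item[Special fillings] If $G$ is virtually special then there are finite index subgroups $P'<P$, for $P\in\PP$, such that every filling with all $N_P<P'$ is hyperbolic and virtually special.
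This is Wise's malnormal special quotient theorem \cite[Theorem~12.2]{Wise}; see also \cite{AGM16}.
\item[Height reduction] If $H<G$ is infinite and quasi-convex then there is a peripheral structure $\PP$, and there are finite index subgroups $P''<P$ contained in $H$, such that in all sufficiently long fillings with all $N_P<P''$ the subgroup $\bar H$ is quasi-convex and has smaller height than $H$ \cite[Appendix]{Agol}.
\end{description}

Virtually special groups are residually finite, so the last two results combine as follows.

\begin{lemma}\label{fill}
Let $H$ be an infinite quasi-convex subgroup of a virtually special hyperbolic group $G$, and let $H'<H$ have finite index.
There is a peripheral structure $\PP$, each member of which has a finite index subgroup contained in $H$, and there are arbitrarily long fillings with all $N_P<H'$, such that $\bar G$ is hyperbolic and virtually special and $\bar H$ is quasi-convex of smaller height than $H$. \qed
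\end{lemma}

\begin{proof}[Proof of Proposition~\ref{start}]
We start with a lattice and add involutions to it in finitely many stages.

\step{Step 1, walls}
Let $K$ be a torsion-free cocompact arithmetic lattice in $\mathrm{Isom}(\HH^n)$ associated to the form $x_1^2+\dots+x_n^2-\sqrt{2}x_{n+1}^2$.
It is virtually special \cite{BHW,HW12}, so its quasi-convex subgroups are separable \cite{HW08}.
The hyperplanes defined over $\mathbb{Q}(\sqrt{2})$ are dense and have cocompact stabilizers.
Choose finitely many of them that bound a compact polytope with a fundamental domain in its interior.
Let $\W$ be the set of their $K$--translates, which we call \emph{walls}.
The family $\W$ is locally finite, and its complementary regions have bounded diameter.

Wall stabilizers are separable, so for every $R$ there is a finite index subgroup of $K$ for which distinct walls in the same orbit are more than $R$ apart.
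In particular, after shrinking $K$ we may assume that distinct walls in the same $K$--orbit are disjoint.
Let $m$ be the number of orbits, and write $K_w$ for the stabilizer of $w$.

By cocompactness and local finiteness there is a positive lower bound for the distance between disjoint walls $u$ and $w$.
Therefore the closest point projection of $u$ to $w$ has uniformly bounded diameter, and $K_u\cap K_w=1$.
A geodesic from a point $y$ to a point of $w$ passes uniformly close to the projection of $y$ to $w$, and walls are convex.
So there is a constant $c$ such that:
\begin{enumerate}
\item[(W1)] A wall that meets $w$ and contains $y$ passes within $c$ of the projection of $y$ to $w$.
\item[(W2)] If $u$ and $w$ are disjoint walls, then the walls that meet $w$ and come within distance $s$ of $u$ all meet a single ball of radius $s+c$.
\end{enumerate}
Define $\rho_0:=0$ and $\rho_{i+1}:=2\rho_i+c$.

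\step{Step 2, wall groups}
Fix $N\geq 1$, to be specified in Step~6.
Given a $K$--invariant set $\V\subset\W$, let $I$ be the set of \emph{letters} $t_{v,j}$ with $v\in\V$ and $1\leq j\leq N$.
The group $K$ acts on $I$ through the first index.
A set of letters is \emph{$\rho$--small} if their walls all meet a single closed ball of radius $\rho$.
Such sets are finite, and they form finitely many $K$--orbits.

A \emph{$\rho$--wall group} on $\V$ is a group $G=\Lambda\rtimes K$, where $\Lambda=\langle I\mid\RR\rangle$ and $\RR$ is a $K$--invariant set of positive words such that:
\begin{itemize}
\item $\RR$ contains $tt$ for every letter $t$, and $tt'tt'$ whenever the walls of $t$ and $t'$ intersect or coincide;
\item the letters of each word in $\RR$ form a $\rho$--small set, and each occurs an even number of times;
\item $\RR$ is closed under erasing all occurrences of a letter.
\end{itemize}
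Such a group is finitely generated.
For $U\subset I$ let $\Lambda_U$ be the subgroup generated by $U$.
By the third condition, erasing the letters outside $U$ defines a retraction $e_U\from\Lambda\to\Lambda_U$, and $\Lambda_U$ is presented by the relators that involve only letters of $U$.
If $U$ is finite then $\lambda k\mapsto e_U(\lambda)$ is a Lipschitz retraction of $G$ onto $\Lambda_U$, so $\Lambda_U$ is undistorted.

If $\lambda\in\Lambda$ is conjugate in $\Lambda$ into both $\Lambda_U$ and $\Lambda_{U'}$, then applying $e_U$ shows that it is conjugate into $\Lambda_{U\cap U'}$.
So there is a smallest such set, which we denote by $\supp\lambda$.
It is finite, and conjugating $\lambda$ by an element of $\Lambda k$ translates it by $k$.

Let $w\in\W\setminus\V$, and let $\lk w$ be the set of letters whose walls meet $w$.
Put
\[e:=e_{\lk w},\qquad H:=\Lambda_{\lk w}\rtimes K_w.\]
Fix a point $o\in\HH^n$ that is not on a wall.
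For $k\in K$ choose $p(k)\in K_w$ such that $p(k)o$ is at bounded distance from the projection of $ko$ to $w$, with $p(k)=k$ for $k\in K_w$.
Define a retraction of sets
\[\Phi\from G\to H,\qquad \Phi(\lambda k):=e(\lambda)p(k).\]
Multiplying $\lambda k$ on the right by a generator of $K$ changes $p(k)$ by a bounded amount.
Multiplying it on the right by a fixed letter $t_{v,j}$ does not change $\Phi$, unless $kv$ meets $w$.
In that case $\Phi$ is multiplied by $t_{v',j}$, where $v'=p(k)^{-1}kv$.
By (W1) the wall $v'$ passes at bounded distance from $o$, so it is one of finitely many.
Thus $\Phi$ is Lipschitz, and $H$ is finitely generated and undistorted.

\step{Step 3, intersections of conjugates}
Suppose that $G$ is a $\rho_i$--wall group.
We claim:
\begin{equation}\label{small}
\parbox{0.85\linewidth}{If $h\in G$ has infinite order and stabilizes two distinct left cosets of $H$ then $h$ is conjugate into $\Lambda_T$ for some $\rho_{i+1}$--small set $T$.}\tag{$*$}
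\end{equation}
We may assume that the cosets are $H$ and $\lambda kH$.
If $kw\neq w$ then the image of $h$ in $K$ lies in $K_w\cap K_{kw}=1$, so $h\in\Lambda$.
The walls of the letters in $\supp h$ meet both $w$ and $kw$, and (W2) proves the claim.

If $kw=w$ then, changing the coset representative, we may assume $k=1$ and $e(\lambda)=1$, with $\lambda\neq 1$.
The map $e$ extends to a homomorphic retraction $\Lambda\rtimes K_w\to H$.
The elements $h$ and $\lambda^{-1}h\lambda$ of $H$ have the same image under it, so $\lambda$ commutes with $h$.
Since $\lambda\neq 1=e(\lambda)$, there is a letter $t\in\supp\lambda\setminus\lk w$.
Its wall $u$ is disjoint from $w$.
The image of $h$ in $K$ preserves the finite set $\supp\lambda$, so it has a power in $K_u\cap K_w=1$.
As $K$ is torsion-free, $h\in\Lambda_{\lk w}$.

Suppose that the wall of some $t'\in\supp h$ is more than $2\rho_i$ from $u$.
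Then no relator involves both $t$ and $t'$, so
\[\Lambda=\Lambda_{I\setminus\{t\}}*_{\Lambda_{I\setminus\{t,t'\}}}\Lambda_{I\setminus\{t'\}}.\]
In the Bass--Serre tree, $h$ fixes the vertex with stabilizer $\Lambda_{I\setminus\{t\}}$.
It fixes no edge, because $t'\in\supp h$.
Hence $\lambda$ fixes that vertex too, contradicting $t\in\supp\lambda$.
So (W2) applies with $s=2\rho_i$, and \eqref{small} follows.

\step{Step 4, filling preserves \eqref{small}}
Suppose that $G$ is a virtually special hyperbolic $\rho_{i+1}$--wall group satisfying \eqref{small}.
Let $T$ be a $\rho_{i+1}$--small set such that $\Lambda_T$ is infinite but $\Lambda_U$ is finite for all $U\subsetneq T$.
Apply Lemma~\ref{fill} to $\Lambda_T$ and its finite index subgroup $\Lambda_T\cap\bigcap_{U\subsetneq T}\ker e_U$.
A resulting filling $\bar G$ is obtained by adding to $\RR$ the $K$--translates of the positive words in $T$ that represent elements of the $N_P$.
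Each letter occurs an even number of times in such a word, and erasing all occurrences of a letter gives a word that is already trivial in $\Lambda$.
So $\bar G$ is again a $\rho_{i+1}$--wall group.

We show that, if the filling is sufficiently long, every infinite order element of $\bar G$ that stabilizes two cosets of $\bar H$ lifts to an element that stabilizes two cosets of $H$.
It then follows that $\bar G$ satisfies \eqref{small}.
The argument is modeled on the proof of height reduction in \cite{AGM09}.
All constants in this step are independent of the filling.

First, there is a $B_0$ such that for each peripheral coset $xP$ either $\Phi(xP)$ has diameter at most $B_0$, or there is an $x'\in G$ with $d(\Phi(xg),x'g)\leq B_0$ for all $g\in P$.
As $\Phi$ is Lipschitz, it is enough to consider $g$ in the finite index subgroup $P\cap\Lambda_T$.
Write $x=\lambda k$ and $U:=T\cap k^{-1}\lk w$.
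Then
\[\Phi(xg)=e(\lambda)k\cdot e_U(g)\cdot k^{-1}p(k)=\Phi(xe_U(g)).\]
If $U\neq T$ then $e_U(g)$ lies in one of finitely many finite groups, which gives the first alternative.
Suppose $U=T$.
Since $\Lambda_T$ is infinite, two letters of $T$ have disjoint walls, and $k^{-1}w$ meets both.
By (W2), $ko$ is at bounded distance from $w$, so $k^{-1}p(k)$ has bounded length.
This gives the second alternative, with $x'=e(\lambda)k$.

Let $Y\subset X$ be the union of $H$ and the horoballs over the peripheral cosets that lie in the $B_0$--neighborhood of $H$.
It is $H$--invariant.
Extend $\Phi$ to the vertices of positive depth as follows.
On a horoball of $Y$ use the identity.
On any other horoball, over $xP$, use the constant map to $\Phi(x)$ in the first alternative and the isometry $x'x^{-1}$ in the second.
This is a coarsely Lipschitz map $X\to Y$ that moves points of $Y$ a bounded distance.
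The map $\Phi\from G\to H$ descends to $\bar G$.
Extend it over each horoball of $\bar X$ by using the formula for one lift of that horoball, chosen in $Y$ if possible.
We obtain a coarse retraction of $\bar X$ onto the image $\bar Y$ of $Y$, with the same constants.
Since $\bar X$ is uniformly hyperbolic, $\bar Y$ is uniformly quasi-convex.

Now let $\bar h$ have infinite order and stabilize distinct cosets $\bar A$ and $\bar A'$ of $\bar H$.
It preserves the two corresponding translates of $\bar Y$, and it is loxodromic on $\bar X$ because the peripheral subgroups of $\bar G$ are finite.
A geodesic line between its fixed points lies uniformly close to both translates and contains a vertex $\bar x$ of depth zero.
So a geodesic from $\bar x$ to $\bar h\bar x$ lies in the $C$--neighborhood of both translates, for some constant $C$.
Let $\bar x=\bar x_0,\dots,\bar x_q=\bar h\bar x$ be its vertices of depth zero, in order.
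A geodesic segment in a horoball that stays at depth at most $C$ has bounded length.
Together with \eqref{exp}, this gives a $B_1\geq B_0$ such that:
\begin{itemize}
\item each $\bar x_j$ is within word distance $B_1$ of both $\bar A$ and $\bar A'$;
\item either $d(\bar x_j,\bar x_{j+1})\leq B_1$, or $\bar x_j$ and $\bar x_{j+1}$ lie on a horoball that belongs to both translates of $\bar Y$.
\end{itemize}
The subgroups $H$ and $\bar H$ are the fixed sets of $\Phi$ in $G$ and $\bar G$.
So, for sufficiently long fillings, no element of $G\setminus H$ of length at most $3B_1$ maps into $\bar H$.
In other words:
\begin{equation}\label{sep}
\text{Cosets of $H$ that are within $3B_1$ and have the same image are equal.}
\end{equation}

Choose a lift $x_0$ of $\bar x_0$, and cosets $A$ and $A'$ within $B_1$ of $x_0$ that lift $\bar A$ and $\bar A'$.
We inductively find lifts $x_j$ of $\bar x_j$ within $B_1$ of $A$ and $A'$.
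If $d(\bar x_j,\bar x_{j+1})\leq B_1$, choose $x_{j+1}$ within $B_1$ of $x_j$.
Some lift of $\bar A$ is within $B_1$ of $x_{j+1}$, and it equals $A$ by \eqref{sep}.
The same goes for $A'$.
Otherwise $\bar x_{j+1}\in\bar x_j\bar P$, where the horoball over $\bar x_j\bar P$ belongs to both translates of $\bar Y$.
Translating by an element of the kernel of the filling, we see that $x_jP$ lies in the $B_0$--neighborhood of some lift of $\bar A$.
By \eqref{sep} this lift is $A$.
The same goes for $A'$, so any lift $x_{j+1}\in x_jP$ will do.

Finally, $h:=x_qx_0^{-1}$ lifts $\bar h$.
The cosets $hA$ and $A$ have the same image and are both within $B_1$ of $x_q$, so $hA=A$.
Likewise $hA'=A'$.

\step{Step 5, adding all the walls}
We show by induction on $i\leq m$ that there is a virtually special hyperbolic $\rho_i$--wall group on the union of the first $i$ orbits of walls.
For $i=0$ take $K$.
Given such a group for some $i<m$, choose $w$ in the next orbit.
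By Step~3 the group satisfies \eqref{small}.
Applying Step~4 repeatedly to the same $T$ lowers the height of $\Lambda_T$ until $\Lambda_T$ is finite.
There are finitely many orbits of $\rho_{i+1}$--small sets, so after finitely many fillings we reach a group $G$ that satisfies \eqref{small} and in which $\Lambda_T$ is finite for every $\rho_{i+1}$--small $T$.
Infinite subgroups of hyperbolic groups contain elements of infinite order, so $H$ is now almost malnormal.
It is quasi-convex by Step~2.

Consider
\[G':=G*_H\bigl(H\times(\mathbb{Z}/2)^N\bigr).\]
Naming the generators of $(\mathbb{Z}/2)^N$ as $t_{w,1},\dots,t_{w,N}$ exhibits $G'$ as a $\rho_{i+1}$--wall group on the first $i+1$ orbits.
An amalgam of hyperbolic groups over a subgroup that is quasi-convex in both and almost malnormal in one is hyperbolic \cite{BF,KM}, so $G'$ is hyperbolic.
Since $G$ is a retract of $G'$, the subgroup $H$ is quasi-convex in $G'$.
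A hyperbolic group that is an amalgam of virtually special groups over a quasi-convex subgroup is virtually special, by Wise's hierarchy theorem \cite[Theorem~13.3]{Wise}.
Quasi-convex subgroups of virtually special hyperbolic groups are virtually special \cite{HW08}, so this applies to $G'$ and completes the induction.

\step{Step 6, the grid map}
The number $\rho:=\rho_m$ does not depend on $N$, so we can use it to choose $N$.
Take a finite index subgroup $K_1<K$ such that distinct walls in the same $K_1$--orbit are more than $2\rho$ apart.
Complementary regions have bounded diameter, so there is an $\ell$ such that every geodesic segment of length $\ell$ that is not contained in a wall crosses two walls in the same $K_1$--orbit.
Take a finite index subgroup $K_2<K_1$ such that distinct walls in the same $K_2$--orbit are more than $\ell$ apart.
Call the $K_2$--orbits of walls \emph{colors}, and call two distinct colors \emph{partners} if they lie in the same $K_1$--orbit.
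Then:
\begin{equation}\label{partners}
\parbox{0.85\linewidth}{Every geodesic segment of length $\ell$ not contained in a wall crosses two walls whose colors are partners.}
\end{equation}
Let $N$ be the number of colors, and use the colors as the second indices of letters.
Let $\Lambda\rtimes K$ be the $\rho$--wall group on $\W$ from Step~5.
Its finite index subgroup $G:=\Lambda\rtimes K_2$ is hyperbolic and virtually special.
Let $S$ consist of a finite symmetric generating set of $K_2$ and one letter from each $K_2$--orbit of letters.

Let $Q$ be the product of infinite dihedral groups $\langle s_{ab},s_{ba}\rangle$, one for each unordered pair $\{a,b\}$ of partners.
Define $\chi(t_{v,b}):=s_{ab}$ if the color $a$ of $v$ is a partner of $b$, and let $\chi$ kill $K_2$ and all other letters.
Distinct letters that map non-trivially to the same factor have walls more than $2\rho$ apart.
So a relator contains at most one such letter for each factor, and contains it an even number of times.
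It follows that $\chi\from G\to Q$ is a homomorphism.

It also follows that, from any starting point, a relator traces a loop that in each coordinate only moves back and forth across a single edge.
A projection $c_B$ collapses either all or none of these moves.
Thus it erases all or none of the occurrences of each letter, and turns the relator into a relator.
A positive word $u$ in the letters that is trivial in $\Lambda$ can be reduced to the empty word by inserting and deleting relators, so $u^B$ is trivial too.
For a word over $S$, move the generators of $K_2$ to the right.
This replaces letters by $K_2$--translates, which have the same images under $\chi$, so it commutes with the operation $u\mapsto u^B$.
Hence $\chi$ is a grid map.

\step{Step 7, the embedding}
Let $v$ be a wall of color $a$ and let $b$ be a partner of $a$.
The walls of colors $a$ and $b$ are pairwise disjoint, so those that separate $o$ from $v$ are linearly ordered.
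Call $b$ \emph{active} at $v$ if there are none, or if the one nearest to $v$ has color $b$.
Let $\tau_v$ be the product of the letters $t_{v,b}$ with $b$ active at $v$.
Then $\tau_v^2=1$, and $\tau_v$ commutes with $\tau_{v'}$ when $v$ meets $v'$.

For $y\in\HH^n$ not on a wall, let $\lambda(y)$ be the product of the elements $\tau_v$, in the order in which the walls $v$ are crossed by a generic path from $o$ to $y$.
This does not depend on the path, since a small loop around a codimension two intersection crosses a family of pairwise intersecting walls twice each.
For any $y\in\HH^n$ choose $k\in K_2$ with $ko$ closest to $y$, and put $f(y):=\lambda(ko)k$.
If $ko$ and $k'o$ are at bounded distance, then $(\lambda(ko)k)^{-1}\lambda(k'o)k'$ is a product of boundedly many letters whose walls pass at bounded distance from $o$, followed by $k^{-1}k'$.
So $f$ is coarsely Lipschitz.
Its composition with $G\to K_2$ is a quasi-isometry, so $f$ is a quasi-isometric embedding.

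Now let $y$ move along a geodesic ray from $o$.
The $\{a,b\}$--coordinate of $\chi(\lambda(y))$ changes exactly when the ray crosses the first wall of color $a$ or $b$, or crosses a wall of one of these colors when the previous such wall had the other.
It is multiplied alternately by $s_{ab}$ and $s_{ba}$, so it moves monotonically along its line.
By \eqref{partners}, some coordinate moves in every interval of length $\ell$.
Since $\chi(f(y))$ is at bounded distance from $\chi(\lambda(y))$, the map $\chi\circ f$ sends rays from $o$ to uniform quasi-geodesics.
Triangles in $\HH^n$ are thin, so every geodesic segment can be cut into two pieces, each uniformly close to a subsegment of a ray from $o$.
Thus $f$ drifts.
\end{proof}

Proposition~\ref{limit} requires a contraction bound in a filling that is known before the filling is chosen.
It comes from the next lemma.
For a single relatively hyperbolic group, statements of this kind are well known \cite{DS,Gerasimov}, and the last step of the proof follows the idea of Gerasimov's Floyd map.
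We give a proof because we need the constant to be uniform.

\begin{lemma}\label{pass}
Let $X$ be a $\delta$--hyperbolic cusped space for a group $G$, with $S$ and $L$ as above, and let $(\cdot|\cdot)$ denote its Gromov product.
For every $c$ there is a $D=D(\delta,L,c)$ such that if $x,y,p\in G$ and $(x|y)_p\leq c$, then every geodesic from $x$ to $y$ in the Cayley graph of $(G,S)$ passes within word distance $D$ of $p$.
\end{lemma}

\begin{proof}
The constants $C,C_1,C_2$ depend only on $\delta$ and $L$, and $C$ may increase from line to line.
Square brackets denote geodesics of $X$.
Let $u,v\in G$ be distinct.

\step{Step 1, $2^{\dep z}\leq Cd(u,v)$ for every vertex $z$ of $[u,v]$}
Fix a horoball, over a coset $gP$.
Let $\beta$ be the depth function on this horoball and $-d_X(\cdot,gP)$ elsewhere, so $\beta$ is $1$--Lipschitz.
For $a\in G$ let $b(a)$ be a point of $gP$ closest to $a$ in $X$.
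The segment $[a,b(a)]$ followed by the vertical ray over $b(a)$ is a geodesic ray, since $\beta$ increases along it at unit speed.

If $d(a,a')=1$ then the two rays are asymptotic and start at adjacent points, so $d_X((b(a),j),(b(a'),j))$ is bounded independently of $j$.
For $j$ just larger than this bound, a geodesic between these vertices stays in the horoball at bounded depth.
Hence $d_P(b(a),b(a'))\leq C$, and so $d_P(b(u),b(v))\leq Cd(u,v)$.
The rays from $u$ and $v$ therefore come within distance one at depth at most $\log_2d(u,v)+C$.
Quadrilaterals are thin, so $\beta\leq\log_2d(u,v)+C$ on $[u,v]$.

\step{Step 2, $d(u,z^\circ)\leq Cd(u,v)$ for every vertex $z$ of $[u,v]$}
Let $z_0,\dots,z_q$ be the vertices of $[u,v]$, and let $u_0,\dots,u_s$ be those of a word geodesic from $u$ to $v$.
Let $z_{j(t)}$ be a vertex of $[u,v]$ closest to $u_t$.
There is a $C_1$ such that $|j(t+1)-j(t)|\leq C_1$, and such that $[u_t,u_{t'}]$ passes within $C_1$ of $z_i$ whenever $j(t)\leq i-C_1$ and $j(t')\geq i+C_1$.

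For each $i$, let $t_i$ be the last time with $j(t)\leq i-C_1$, or $0$ if there is none.
Let $t_i'$ be the first later time with $j(t)\geq i+C_1$, or $s$ if there is none.
In all cases $t_i<t_i'$ and $[u_{t_i},u_{t_i'}]$ passes within $C_1$ of $z_i$.
By Step~1, $2^{\dep z_i}\leq C(t_i'-t_i)$.
On the interval from $t_i$ to $t_i'$ we have $|j(t)-i|\leq 2C_1$, so each $t$ lies in boundedly many of these intervals.
Therefore
\[d(u,z^\circ)\leq L\sum_i2^{\dep z_i}\leq Cs.\]

\step{Step 3, conclusion}
Some vertex $z$ of $[u,v]$ has $d_X(p,z)\leq(u|v)_p+C$.
By Step~2 and \eqref{exp}, $d(p,u)\leq Cd(u,v)+C2^{(u|v)_p}$.
So there is a $C_2$ such that
\begin{equation}\label{product}
d(u,v)\leq d(p,u)/C_2\quad\Longrightarrow\quad(u|v)_p\geq\log_2d(p,u)-C_2.
\end{equation}

Let $a_0$ be a vertex closest to $p$ on the given word geodesic, and put $r:=d(p,a_0)$.
We must bound $r$, so assume $r\geq 6C_2$.
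A vertex of the geodesic at distance $s$ from $a_0$ is at distance at least $\max\{r,s-r\}\geq(r+s)/3$ from $p$.
Choose vertices $a_0,a_1,\dots$ along the geodesic towards $x$, at distances $s_i$ from $a_0$, with $s_{i+1}-s_i=\lfloor(r+s_i)/(3C_2)\rfloor$, except that the last step may be shorter and ends at $x$.
The numbers $r+s_i$ grow geometrically, so \eqref{product} gives
\[(a_i|a_{i+1})_p\geq\log_2r+i/C-C.\]
Group the steps into consecutive blocks of $1,2,4,\dots$ steps.
By hyperbolicity, the endpoints of the block with $2^j$ steps have Gromov product at least $\log_2r+(2^j-1)/C-C(j+1)$.
Joining the blocks costs a further $C(j+1)$ for that block.
Hence $(a_0|x)_p\geq\log_2r-C$.
This also holds if $a_0=x$, by \eqref{exp}.
The same estimate holds for $y$, so $c\geq(x|y)_p\geq\log_2r-C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{limit}]
Call a quotient of the given group \emph{good} if it is hyperbolic and virtually special, $\chi$ descends to a grid map on it, and $f$ descends to a quasi-isometric embedding.
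We write $\Z$ for the image of $\Y$ in any quotient.
In Steps~1--4, $G$ is an arbitrary good quotient.

\step{Step 1, filling a box}
For a box $B$ containing the origin, let $H_B<G$ consist of the elements represented by words that trace loops in $B$.
It is finitely generated, and $\ker\chi$ is the directed union of these subgroups.
The map $u\mapsto u^B$ is a $1$--Lipschitz map from $G$ to a bounded neighborhood of $H_B$ that fixes $H_B$.
So $H_B$ is undistorted, and hence quasi-convex.

Suppose that some $H_B$ is infinite, and choose such a $B$ with as few vertices as possible.
For any box $B'$, the map $u\mapsto u^{B'}$ is a homomorphism $H_B\to G$.
It depends only on which edges of $B$ are collapsed by $c_{B'}$, so there are finitely many of these homomorphisms.
If no edge is collapsed then it is the inclusion.
Otherwise its image lies in $H_{B''}$ for a translate $B''$ of the smaller box $c_{B'}(B)$, and is finite.
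Let $H'$ be the intersection of the kernels of the homomorphisms of the second kind.
Apply Lemma~\ref{fill} to $H'<H_B$ to get a peripheral structure $\PP$ and fillings $\bar G$.

Since $H_B<\ker\chi$, the map $\chi$ descends to $\bar G$.
It is still a grid map.
Indeed, a word $u$ that is trivial in $\bar G$ is equal in $G$ to a product $\prod v_iu_iv_i^{-1}$, where each $u_i$ traces a loop in $B$ and represents an element of some $N_P$.
For a box $B'$ put $B_i:=\chi(v_i)^{-1}B'$.
Then
\[u^{B'}=\prod v_i^{B'}u_i^{B_i}(v_i^{B'})^{-1}\quad\text{in }G.\]
As $N_P<H'$, each $u_i^{B_i}$ is equal in $G$ to $u_i$ or to $1$.
So $u^{B'}=1$ in $\bar G$.

In Steps~2--4 the fillings are sufficiently long, and constants depend on $G$, $\PP$, and $f$, but not on the filling.

\step{Step 2, $\bar f\from\Y\to\bar X$ is a uniform quasi-isometric embedding}
The map is uniformly coarsely Lipschitz.
Each $P\in\PP$ is virtually contained in $\ker\chi$, so $\chi(P)$ is finite.
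Hence $z\mapsto\chi(z^\circ)$ is uniformly Lipschitz on the vertices of $\bar X$.
Since $f$ drifts, a geodesic from $y$ to $y'$ in $\Y$ is the union of two segments $\alpha$ and $\alpha'$, starting at a common point $y_0$, that $\bar f$ sends to uniform quasi-geodesics of $\bar X$.
It remains to bound the Gromov product of $\bar f(y)$ and $\bar f(y')$ at $\bar f(y_0)$.

If it is at least $t$, then there are $s$ and $s'$ between $t/C-C$ and $Ct+C$ such that $\bar f(\alpha(s))$ and $\bar f(\alpha'(s'))$ are within $C$ in $\bar X$.
By \eqref{exp}, their word distance in $\bar G$ is at most $L2^C$.
On the other hand, $\alpha(s)$ and $\alpha'(s')$ are at distance $s+s'$ in $\Y$.
So we can fix $t$ large enough that their images in $G$ are more than $L2^C$ apart.
Their distance in $G$ is also bounded above in terms of $t$, so it is preserved by sufficiently long fillings.
This is a contradiction.

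Since $d_{\bar X}\leq d$, the map $\bar f$ is also a uniform quasi-isometric embedding into $\bar G$.
In particular, $\bar G$ is good.

\step{Step 3, the contraction gauge of $\Z$ in $\bar G$ is uniformly bounded}
By Step~2, $\Z$ is uniformly quasi-convex in $\bar X$.
For $x\in\bar G$ let $\nu(x)$ be a point of $\Z$ closest to $x$ in $\bar X$.
There is a $c$ such that $(x|z)_{\nu(x)}\leq c$ for all $z\in\Z$, and such that $(x|y)_{\nu(x)}\leq c$ whenever $d_{\bar X}(\nu(x),\nu(y))>c$.
Let $D$ be the constant from Lemma~\ref{pass}.

Let $z\in\pi_\Z(x)$, where the projection is taken in the word metric.
A word geodesic from $x$ to $z$ contains a point within $D$ of $\nu(x)$.
That point is within $D$ of $z$, because $z$ is a closest point of $\Z$ to it.
So $\pi_\Z(x)$ lies within $2D$ of $\nu(x)$.

Suppose that $x,y\in\bar G$ satisfy $d(x,y)\leq d(x,\Z)+3$.
If $d_{\bar X}(\nu(x),\nu(y))\leq c$ then $d(\nu(x),\nu(y))\leq L2^c$.
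Otherwise a word geodesic from $x$ to $y$ has points within $D$ of $\nu(x)$ and of $\nu(y)$.
Both are at least $d(x,\Z)-D$ from $x$, so both lie in the final segment of length $D+3$.
Thus $d(\nu(x),\nu(y))\leq 3D+3$.
In either case $\pi_\Z(x)\cup\pi_\Z(y)$ has uniformly bounded diameter.
The extra $3$ takes care of points in the interior of edges, whose projections are contained in those of the endpoints.

\step{Step 4, the gauge is unchanged at small scales}
Fix $R\geq 2$.
If two elements of the $R$--neighborhood of $\Z$ in $G$ have the same image in $\bar G$, then by Step~2 their distance in $G$ is bounded in terms of $R$.
So sufficiently long fillings are injective on this neighborhood.

Any quotient map that is injective on the $R$--neighborhood of $\Z$ induces, by path lifting, an isomorphism between the subgraphs spanned by the $(R-1)$--neighborhoods of $\Z$ in the two groups.
The points and geodesics involved in the definition of $\sigma(r)$ lie within $2r$ of $\Z$.
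So such a quotient map preserves $\sigma(r)$ whenever $2r+2\leq R$.

\step{Step 5, the limit}
Let $G_0$ be the given group.
Since $\Z$ is quasi-convex in $G_0$, its gauge there is bounded by some $D_0$.
We construct good quotients $G_0\to G_1\to\cdots$ and numbers $r_0<r_1<\cdots$ tending to infinity.
Given $G_j$, choose a box and a peripheral structure as in Step~1, keeping the box from the previous stage if its subgroup is still infinite.
Step~3 gives a bound $D_{j+1}$ for the gauge in all sufficiently long fillings.
Choose $r_j$ with $\kappa(r_j)\geq D_{j+1}$.
Only then choose the filling $G_{j+1}$, long enough to be injective on the $(2r_j+2)$--neighborhood of $\Z$.

If at some stage every $H_B$ is finite, then that group is the required quotient, with a bounded gauge.
Otherwise let $G_\infty$ be the direct limit.
Each filling lowers the height of the chosen $H_B$, so that subgroup eventually becomes finite.
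Only finitely many boxes containing the origin have a given number of vertices, so every $H_B$ is finite in $G_\infty$.
Thus $G_\infty\to Q$ has locally finite kernel.

The map $G_j\to G_\infty$ is injective on the $(2r_j+2)$--neighborhood of $\Z$.
By Step~4, the gauge $\sigma$ of $\Z$ in $G_\infty$ agrees with its gauge in $G_j$ for $r\leq r_j$.
Hence $\sigma(r)\leq D_0$ for $r\leq r_0$, and
\[\sigma(r)\leq D_{j+1}\leq\kappa(r_j)\leq\kappa(r)\qquad\text{for }r_j<r\leq r_{j+1}.\]

Finally, we may assume from the outset that $\kappa(r)\leq\sqrt{r}$.
Then $\Z$ is Morse in $G_\infty$, so geodesics between its points stay in a fixed neighborhood of $\Z$.
For some $j$ this neighborhood lifts isomorphically to $G_j$.
Distances between points of $\Z$ are therefore the same in $G_\infty$ as in $G_j$, and $\Y\to G_\infty$ is a quasi-isometric embedding.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Agol} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves, and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.
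\bibitem{AGM09} I.~Agol, D.~Groves, and J.~F. Manning, \emph{Residual finiteness, QCERF and fillings of hyperbolic groups}, Geom. Topol. \textbf{13} (2009), 1043--1073.
\bibitem{AGM16} I.~Agol, D.~Groves, and J.~F. Manning, \emph{An alternate proof of Wise's malnormal special quotient theorem}, Forum Math. Pi \textbf{4} (2016), e1.
\bibitem{ABJLMS} G.~Arzhantseva, M.~R. Bridson, T.~Januszkiewicz, I.~J. Leary, A.~Minasyan, and J.~\'Swi\c{a}tkowski, \emph{Infinite groups with fixed point properties}, Geom. Topol. \textbf{13} (2009), 1229--1263.
\bibitem{ACGH} G.~N. Arzhantseva, C.~H. Cashen, D.~Gruber, and D.~Hume, \emph{Characterizations of Morse quasi-geodesics via superlinear divergence and sublinear contraction}, Doc. Math. \textbf{22} (2017), 1193--1224.
\bibitem{BHW} N.~Bergeron, F.~Haglund, and D.~T. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. (2) \textbf{83} (2011), 431--448.
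\bibitem{BF} M.~Bestvina and M.~Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. \textbf{35} (1992), 85--101.
\bibitem{BS} M.~Bonk and O.~Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. \textbf{10} (2000), 266--306.
\bibitem{BH} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{Cashen} C.~H. Cashen, \emph{Morse subsets of CAT(0) spaces are strongly contracting}, Geom. Dedicata \textbf{204} (2020), 311--314.
\bibitem{Cordes} M.~Cordes, \emph{Morse boundaries of proper geodesic metric spaces}, Groups Geom. Dyn. \textbf{11} (2017), 1281--1306.
\bibitem{CH} M.~Cordes and D.~Hume, \emph{Stability and the Morse boundary}, J. Lond. Math. Soc. (2) \textbf{95} (2017), 963--988.
\bibitem{DS} C.~Dru\c{t}u and M.~Sapir, \emph{Tree-graded spaces and asymptotic cones of groups}, Topology \textbf{44} (2005), 959--1058.
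\bibitem{DT} M.~G. Durham and S.~J. Taylor, \emph{Convex cocompactness and stability in mapping class groups}, Algebr. Geom. Topol. \textbf{15} (2015), 2839--2859.
\bibitem{EZ} J.~Eike and A.~Zalloum, \emph{Regular languages for contracting geodesics}, arXiv:1809.02692.
\bibitem{Gerasimov} V.~Gerasimov, \emph{Floyd maps for relatively hyperbolic groups}, Geom. Funct. Anal. \textbf{22} (2012), 1361--1399.
\bibitem{GMRS} R.~Gitik, M.~Mitra, E.~Rips, and M.~Sageev, \emph{Widths of subgroups}, Trans. Amer. Math. Soc. \textbf{350} (1998), 321--329.
\bibitem{GM08} D.~Groves and J.~F. Manning, \emph{Dehn filling in relatively hyperbolic groups}, Israel J. Math. \textbf{168} (2008), 317--429.
\bibitem{GM18} D.~Groves and J.~F. Manning, \emph{Dehn fillings and elementary splittings}, Trans. Amer. Math. Soc. \textbf{370} (2018), 3017--3051.
\bibitem{HW08} F.~Haglund and D.~T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.
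\bibitem{HW12} F.~Haglund and D.~T. Wise, \emph{A combination theorem for special cube complexes}, Ann. of Math. (2) \textbf{176} (2012), 1427--1482.
\bibitem{KM} O.~Kharlampovich and A.~Myasnikov, \emph{Hyperbolic groups and free constructions}, Trans. Amer. Math. Soc. \textbf{350} (1998), 571--613.
\bibitem{LS} C.~J. Leininger and S.~Schleimer, \emph{Hyperbolic spaces in Teichm\"uller spaces}, J. Eur. Math. Soc. \textbf{16} (2014), 2669--2692.
\bibitem{OOS} A.~Yu. Olshanskii, D.~V. Osin, and M.~V. Sapir, \emph{Lacunary hyperbolic groups}, Geom. Topol. \textbf{13} (2009), 2051--2140.
\bibitem{Osin} D.~V. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. \textbf{167} (2007), 295--326.
\bibitem{Wise} D.~T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton University Press, 2021.
\end{thebibliography}

\end{document}
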